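# Harmonic analysis of the critically decaying Anderson model: exact return and dispersion exponents

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the almost sure rate of decay in time, without time averaging, for the half-line Schrödinger operator with random potential $\lambda\omega_n n^{-1/2}$ in its singular continuous phase. Put $a=\lambda/\sqrt{4-E^2}$. Near the energy $E$, the spectral measure has Fourier dimension $1-2a^2$ if $a\le 1/2$, and $2(1-a)^2$ if $1/2\le a<1$. Away from the band centre we also find the exact exponent of the $\ell^\infty$ dispersive estimate, which has a third regime for $a<1/3$. No regularity of the disorder is assumed, so Bernoulli potentials are included.

The proofs carry the vector-valued martingale method of Chen, Han, Qiu and Wang from Mandelbrot cascades to products of transfer matrices, where spatial independence is absent.

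## 1. Introduction

### 1.1. Main results

Simon [Sim82] and Delyon, Simon and Souillard [DSS] identified $n^{-1/2}$ as the borderline decay rate for random potentials in one dimension. The critical model is the operator on $\ell^2(\mathbb N)$ given by
$$
(H\psi)(n)=\psi(n+1)+\psi(n-1)+\frac{\lambda\omega_n}{\sqrt n}\psi(n),\qquad \psi(0)=0 .
$$
Throughout, $0<\lambda<2$, and the $\omega_n$ are independent real random variables with
$$
\mathbb E\omega_n=0,\qquad \mathbb E\omega_n^2=1,\qquad \sup_n\|\omega_n\|_\infty<\infty .
$$
Let $\mu$ be the spectral measure of the cyclic vector $\delta_1$, and put
$$
a(E)=\frac{\lambda}{\sqrt{4-E^2}},\qquad |E|<2 .
$$
Kiselev, Last and Simon [KLS] found the phase diagram in 1998, under an absolute continuity assumption on the disorder. Almost surely, $\mu$ is pure point where $a>1$. Where $a<1$ it is singular continuous, with local Hausdorff dimension $1-a^2$.

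**The pointwise decay problem.** For a nonzero real $\chi\in C_c^\infty((-2,2))$, set
$$
\psi_t=e^{-itH}\chi(H)\delta_1,\qquad a_\chi=\max_{E\in\operatorname{supp}\chi}a(E).
$$
The return amplitude $\psi_t(1)=\int e^{-itE}\chi\,d\mu$ is the Fourier transform of $\chi\mu$. Continuity and dimension properties of $\mu$ control only its time averages (see [Las]). They leave three questions open in the phase $a_\chi<1$.

- *Rajchman property:* does $\psi_t(1)$ tend to zero?
- *Fourier dimension:* what is the exact power of decay of $|\psi_t(1)|^2$?
- *Dispersion:* what is the exact power of decay of $\sup_x|\psi_t(x)|^2$?

The first two are the questions of Kahane's programme on natural random measures [Kah], asked for $\mu$. To our knowledge even the first had not been answered. Define
$$
D(a)=\begin{cases}1-2a^2,&0<a\le \frac12,\\ 2(1-a)^2,&\frac12\le a<1,\end{cases}
\qquad
D_\infty(a)=\min\{D(a),\,1-a+a^2\}.
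$$
Both functions are continuous and decreasing, and $D_\infty(a)<D(a)$ exactly when $a<1/3$.

**Theorem 1.1 (Exact Fourier dimension).** *If $a_\chi<1$, then almost surely*
$$
\limsup_{t\to\infty}\frac{\log|\psi_t(1)|^2}{\log t}=-D(a_\chi).
$$
*In other words, $\chi\mu$ has Fourier dimension $D(a_\chi)$.*

**Theorem 1.2 (Exact dispersion exponent).** *If $a_\chi<1$ and $0\notin\operatorname{supp}\chi$, then almost surely*
$$
\limsup_{t\to\infty}\frac{\log\|\psi_t\|_{\ell^\infty}^2}{\log t}=-D_\infty(a_\chi).
$$

*Remark.* The energy $0$ is allowed in Theorem 1.1. It is excluded from Theorem 1.2 because the free dispersion relation has an inflection point there. We do not determine the dispersion exponent at that energy.

**Corollary 1.3 (Rajchman property).** *Almost surely, the Fourier transform of the restriction of $\mu$ to $\{|E|<\sqrt{4-\lambda^2}\}$ vanishes at infinity. In particular, $H$ has no eigenvalue in this interval, even for Bernoulli disorder.*

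### 1.2. Consequences and discussions

*A. Comparison with multiplicative chaos.* With $\gamma=\sqrt2\,a$, the number $D(a)$ is the Fourier dimension of one-dimensional Gaussian multiplicative chaos (GMC), conjectured by Garban and Vargas [GV] and established by Lin, Qiu and Tan [LQT]. It is strictly smaller than the Hausdorff dimension $1-a^2$.

*B. The third regime.* The following heuristic explains the exponent $1-a+a^2$. At energy resolution $t^{-1/2}$, the spectral density has peaks of height $t^{a-a^2/2}$. Such a peak launches a wave packet. Dispersion multiplies its intensity by $t^{-1}$, and backscattering between the sites $t^{1/2}$ and $t$ multiplies it by $t^{-a^2/2}$. For $a<1/3$ the packet remains higher than the wave at the origin.

*C. Convolution squares.* If $a_\chi<1/2$, then $\widehat{\chi\mu}\in L^4$, so $\chi\mu*\chi\mu$ has an $L^2$ density. Thus for $\lambda<1$ the operator $H\otimes1+1\otimes H$ almost surely has some absolutely continuous spectrum.

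### 1.3. Main ingredients: vector-valued martingales and transfer matrices

Chen, Han, Qiu and Wang [CHQW] treat the Fourier coefficients of a cascade as one martingale with values in $\ell^q$. A large $q$ controls all frequencies together. A separate exponent $p\le2$ measures the mass and detects the freezing transition. We use this scheme, with the Prüfer densities $\rho_n$ of §2.2 in place of the cascade densities.

**Part 1. Two nested martingales.** Each level of a cascade has many independent weights. Here each step brings one variable $\omega_n$, shared by all energies. We show that the array defining the square function is itself a martingale in $\ell^q(\ell^2)$, up to a drift of bounded variation. The Hausdorff–Young inequality then replaces spatial independence.

**Part 2. Resonances.** The density $\rho_n$ has peaks much narrower than $1/n$. We prove that it retains enough fractional smoothness in $L^p$ for every $a<1$.

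**Part 3. Thick energies.** The estimate of Part 1 also applies to powers of $\rho_n$. This produces the energies at which $\rho_n$ is exceptionally large, and these show that the exponents are sharp.

### 1.4. Literature review

The continuum model was analysed by Kotani and Ushiroya [KU]. Time-averaged transport bounds for random decaying potentials are due to Germinet, Kiselev and Tcheremchantsev [GKT]. Pointwise Fourier decay of singular spectral measures was obtained for sparse potentials by Simon [Sim96] and by Krutikov and Remling [KR]. For recent work on Fourier decay and dispersion in almost periodic models, see [Lec, WZ, BDFY].

The closest precedent for Theorem 1.1 is an exactly solvable unitary model. Chhaibi and Najnudel [CN] proved that one particular law of rotation-invariant Verblunsky coefficients has normalized GMC as its orthogonality measure. No such identity is used here.

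### 1.5. Organization of the paper

Section 2 contains preliminaries. Section 3 proves the martingale estimate, and §4 studies the transfer matrices. The decay estimates are in §5 and the thick energies in §6. The main results are deduced in §7. A routine moment calculation is left to the Appendix.

## 2. Preliminaries

### 2.1. Notation

Write $E=2\cos k$ with $0<k<\pi$, so that $a=\lambda/(2\sin k)$. We work on a compact interval $I\subset(0,\pi)$ and put $\underline a=\min_Ia$, $\bar a=\max_Ia$. The norm $\|\cdot\|_p$ refers to $dk$, and $p'$ is the conjugate exponent. The letters $K,L,M,N,R,X$ denote elements of $\{1,2,4,\dots\}$. Let $\mathcal F_n=\sigma(\omega_1,\dots,\omega_n)$.

Constants in $\lesssim$ are deterministic. They may depend on $I$, $\lambda$, the bound on the $\omega_n$, and fixed exponents and cutoffs. A factor $R^{o(1)}$ in an upper bound means that almost surely, for each $\varepsilon>0$, the bound holds with $CR^\varepsilon$, where $C$ is random but independent of the running parameters.

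A family of random variables $B_N$ is *tame* if $\|B_N\|_{L^q(\mathbb P)}\lesssim_{q,\varepsilon}N^\varepsilon$ for all $q<\infty$ and $\varepsilon>0$. By Borel–Cantelli, $|B_N|\le N^{o(1)}$ in that case.

### 2.2. Prüfer variables

Let $u$ solve the eigenvalue equation at energy $E$ with $u(0)=0$, $u(1)=1$. As functions of $E$, the $u(n)$ are the orthonormal polynomials of $\mu$, and $\psi_t(x)=\int e^{-itE}\chi\,u(x)\,d\mu$. Define
$$
\zeta_n=u(n+1)-e^{-ik}u(n),\qquad \rho_n=|\zeta_n|^{-2}.
$$
If the potential is set to zero after site $n$, the spectral measure on $(-2,2)$ becomes $\frac2\pi\rho_n\sin^2k\,dk$. This is the classical Jost function formula. The truncated operators converge strongly to $H$, which gives the Carmona-type identity (cf. [Car])
$$
\psi_t(x)=\lim_{n\to\infty}\int e^{-itE}g\,u(x)\rho_n\,dk,\qquad g=\tfrac2\pi\chi(2\cos k)\sin^2k. \tag{2.1}
$$

Put $v_n=a\omega_n/\sqrt n$. The eigenvalue equation reads $\zeta_0=1$, $\zeta_n=T_n\zeta_{n-1}$, where
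$$
T_n\xi=e^{ik}\xi-2v_n\operatorname{Im}(e^{ik}\xi).
$$
The map $T_n$ is real-linear on $\mathbb C$, has determinant one, and satisfies $\|T_n\|+\|\partial_kT_n\|\lesssim1$. Let $T_{n,m}=T_n\cdots T_{m+1}$.

The unimodular number $z_n=e^{-2ik}\overline{\zeta_{n-1}}/\zeta_{n-1}$ is $\mathcal F_{n-1}$-measurable. With $\Lambda(v,z)=1+iv(1-z)$, we have
$$
\zeta_n=e^{ik}\zeta_{n-1}\Lambda(v_n,z_n),\qquad z_{n+1}=e^{-2ik}z_n\frac{\overline{\Lambda(v_n,z_n)}}{\Lambda(v_n,z_n)}. \tag{2.2}
$$
The function $\Lambda$ has no zero on $\mathbb R\times\mathbb T$, where $\mathbb T$ is the unit circle. For real $s$, Taylor's formula gives
$$
|\Lambda|^{-2s}=1-2sv\operatorname{Im}z+v^2\big(s(s-1)+2s\operatorname{Re}z-s(s+1)\operatorname{Re}z^2\big)+O(|v|^3). \tag{2.3}
$$

### 2.3. Centred products

A *centred product* is a sequence $W_n=\prod_{m\le n}\Phi(v_m,z_m)$, where $\Phi$ is smooth on $\mathbb R\times\mathbb T$ and
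$$
\Phi(v,z)=1+vP_1(z)+v^2P_2(z)+O(|v|^3),\qquad P_1,P_2\in\operatorname{span}\{z^{\pm1},z^{\pm2}\}.
$$
We use two examples:
$$
W^{(s)}_n=\rho_n^s\exp\Big(-s(s-1)\sum_{m\le n}v_m^2\Big),\qquad Y_n=\frac{c_ne^{ink}}{\zeta_n},\quad\text{where } c_n=\prod_{m\le n}(1+iv_m).
$$
The first is centred by (2.3), and $W^{(1)}_n=\rho_n$. The second is centred because $(1+iv)/\Lambda=1+ivz+v^2(z-z^2)+O(|v|^3)$. The factor $1/c_n$ is the analogue of the O'Doherty–Anstey attenuation of a wave front [FGPS].

The variable $\Xi=1+\sup_n|\sum_{m\le n}(\omega_m^2-1)/m|$ has all exponential moments, by the maximal Azuma inequality. Uniformly on $I$,
$$
\sum_{m\le n}v_m^2=a^2\log n+O(\Xi),\qquad \log|c_n|=\tfrac12a^2\log n+O(\Xi),\qquad |\partial_k\log c_n|\lesssim\sqrt n. \tag{2.4}
$$
Moreover, $\partial_k^j\log c_n=ia^{(j)}\sum_{m\le n}\omega_m/\sqrt m+O(\log 2n)$. The last sum is almost surely $o(\log n)$, by Kolmogorov's strong law. Hence
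$$
\|1/c_n\|_{C^3(I)}\le n^{-\underline a^2/2+o(1)}. \tag{2.5}
$$

### 2.4. Standard vector-valued martingale inequalities

Let $2\le q<\infty$. For martingale differences $d_n$ with values in $\ell^q$, the vector-valued Burkholder inequality states that
$$
\Big\|\sum d_n\Big\|_{L^2(\mathbb P;\ell^q)}\lesssim_q\Big\|\Big(\sum|d_n|^2\Big)^{1/2}\Big\|_{L^2(\mathbb P;\ell^q)}. \tag{2.6}
$$
The space $\mathbb X=\ell^q(\ell^2)$ has martingale type 2. That is, martingale differences with values in $\mathbb X$ satisfy
$$
\mathbb E\Big\|\sum d_n\Big\|_{\mathbb X}^2\lesssim_q\sum\mathbb E\|d_n\|_{\mathbb X}^2. \tag{2.7}
$$
See [Pis, Chapters 5 and 10].

## 3. A vector-valued estimate on a dyadic block

For $f\in L^1(I)$, put
$$
[f]_N=\Big(\frac1N\sum_{|j|\le4N}\Big|\int_Ife^{ijk}dk\Big|^2\Big)^{1/2}.
$$
The Hausdorff–Young and Hölder inequalities give
$$
[f]_N\lesssim N^{-1/p'}\|f\|_p,\qquad 1\le p\le2. \tag{3.1}
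$$
Given a centred product $W$, an *amplitude at scale $N$* is a function $W_{n-1}(k)G(k,z_n(k))$ with $N<n\le2N$ and $\|G\|_{C^1(I\times\mathbb T)}\le1$.

**Proposition 3.1.** *Let $\mathcal T$ be a finite set. For each $\tau\in\mathcal T$, fix integers $N\le n_\tau\le n'_\tau\le2N$ and an $\mathcal F_{n_\tau}$-measurable function $f_\tau\in C(I)$. Let $S$ be a random variable such that $[f_\tau A]_N\le S$ for every $\tau$ and every amplitude $A$ at scale $N$. Then, for $2\le q<\infty$,*
$$
\Big\|\max_\tau\Big|\int_If_\tau\,(W_{n'_\tau}-W_{n_\tau})\,dk\Big|\Big\|_{L^2(\mathbb P)}\lesssim_q|\mathcal T|^{1/q}\|S\|_{L^2(\mathbb P)}.
$$

*Proof. Step 1: the outer martingale.* We have
$$
W_n-W_{n-1}=\frac{\omega_n}{\sqrt n}\,aW_{n-1}P_1(z_n)+\frac{\omega_n^2}{n}\,a^2W_{n-1}P_2(z_n)+n^{-3/2}A''_n,
$$
where $A''_n$ is a bounded multiple of an amplitude. Since $|\int f_\tau A''_n|\lesssim N^{1/2}S$, the last terms contribute $O(S)$ in total.

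The other terms are linear combinations of terms built from $U_n=a^\iota W_{n-1}z_n^l$, with $\iota\in\{1,2\}$ and $l\in\{\pm1,\pm2\}$. Fix $\iota,l$ and define the array
$$
b(\tau,n)=\mathbf 1_{\{n_\tau<n\le n'_\tau\}}\int_If_\tau U_n\,dk .
$$
We regard $b$ as an element of $\mathbb X=\ell^q_\tau(\ell^2_n)$. The vector $b(\cdot,n)$ is $\mathcal F_{n-1}$-measurable. Apply (2.6) to $\sum_n\omega_nn^{-1/2}b(\cdot,n)$, and Cauchy–Schwarz to $\sum_n\omega_n^2n^{-1}b(\cdot,n)$. Both sums have $L^2(\mathbb P;\ell^q)$ norm $\lesssim N^{-1/2}\|b\|_{L^2(\mathbb P;\mathbb X)}$. It remains to show that
$$
\|b\|_{L^2(\mathbb P;\mathbb X)}\lesssim N^{1/2}|\mathcal T|^{1/q}\|S\|_{L^2(\mathbb P)}. \tag{3.2}
$$

*Step 2: the inner martingale.* By (2.2), $U_{m+1}=e^{-2ilk}U_m\Psi(v_m,z_m)$ for a smooth $\Psi$ with $\Psi(0,\cdot)=1$. Therefore
$$
U_{m+1}=e^{-2ilk}\Big(U_m+\frac{\omega_m}{\sqrt m}A_m+\frac1mA'_m\Big).
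$$
Here $U_m,A_m,A'_m$ are bounded multiples of amplitudes, and $A_m$ is $\mathcal F_{m-1}$-measurable. Iterating from $m=n_\tau+1$ gives
$$
b=b_0+\sum_{N<m<2N}\frac{\omega_m}{\sqrt m}\,d_m+\sum_{N<m<2N}\frac1m\,d'_m, \tag{3.3}
$$
where
$$
b_0(\tau,n)=\mathbf 1_{\{n_\tau<n\le n'_\tau\}}\int_I f_\tau U_{n_\tau+1}e^{-2il(n-n_\tau-1)k}dk,
$$
$$
d_m(\tau,n)=\mathbf 1_{\{n_\tau<m<n\le n'_\tau\}}\int_If_\tau A_me^{-2il(n-m)k}dk,
$$
and $d'_m$ is defined in the same way from $A'_m$.

For fixed $\tau$, the entries of each array are Fourier coefficients of a single function, at distinct frequencies of size at most $4N$. So $b_0,d_m,d'_m$ all have $\mathbb X$-norm $\lesssim N^{1/2}|\mathcal T|^{1/q}S$. The array $d_m$ is $\mathcal F_{m-1}$-measurable. We obtain (3.2) by applying (2.7) to the first sum in (3.3) and the triangle inequality to the second. ∎

**Corollary 3.2.** *Suppose that a family as in Proposition 3.1 is given for each pair $N\le R$, with $|\mathcal T|\lesssim R^2$ and $S=\widetilde B_N\Sigma_{N,R}$. Assume that $\widetilde B_N$ is tame and that $\Sigma_{N,R}>0$ is $\mathcal F_N$-measurable. Then*
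$$
\max_\tau\Big|\int_If_\tau\,(W_{n'_\tau}-W_{n_\tau})\,dk\Big|\le R^{o(1)}\Sigma_{N,R}.
$$

*Proof.* Apply Proposition 3.1 to $f_\tau/\Sigma_{N,R}$ with $q$ large. The maximum exceeds $R^\varepsilon\Sigma_{N,R}$ with probability $\lesssim R^{-\varepsilon}$. This is summable over dyadic $N\le R$. ∎

## 4. Elementary analysis of the transfer matrices

### 4.1. Moments

The following estimate is proved in the Appendix. Its last factor reflects the band centre anomaly [KW], and is bounded if $\pi/2\notin I$.

**Lemma 4.1.** *Let $s\in\mathbb R$, $k\in I$, $\delta=|k-\pi/2|$, $1\le m\le n$ and $|\xi|=1$. Then*
$$
\mathbb E|T_{n,m}\xi|^{-2s}\lesssim_s\Big(\frac nm\Big)^{a^2s(s-1)}\min\Big\{\frac nm,\,1+\frac1{m\delta}\Big\}^{a^2|s(s+1)|}.
$$
*By independence, the same bound holds for $\mathbb E[(\rho_n/\rho_m)^s\mid\mathcal F_m]$.*

### 4.2. The local scale of regularity

Define, with maxima over dyadic indices,
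$$
\rho_N^*=\max_{X\le N}\frac{\rho_N}{\rho_X},\qquad \Theta_N=\max_{M\le L\le N}\frac{M\rho_L}{\rho_M}.
$$
These functions are $\mathcal F_N$-measurable, and $\rho_N\lesssim\rho^*_N$, $\Theta_N\ge N$. The next lemma shows that $\zeta_N$ is nearly constant on the scale $1/\Theta_N$.

**Lemma 4.2.** *There is a tame family $B_N\ge1$ with the following properties.*

1. *$B_N^{-1}\le\rho_n/\rho_m\le B_N$ on $I$ whenever $1\le m\le n\le\min(2m,2N)$.*
2. *If $k,k'\in I$ and $\eta:=B_N\Theta_N(k)|k-k'|\le1$, then $|\zeta_n(k')/\zeta_n(k)-1|\le\eta/2$ for all $n\le2N$.*

*Proof.* Let $B$ be the supremum of $\|T_{n,m}(k)\|$ over $k\in I$ and the pairs in (1). For such a pair, Lemma 4.1 and the product rule give $\mathbb E\|T_{n,m}\|^q\lesssim_q1$ and $\mathbb E\|\partial_kT_{n,m}\|^q\lesssim_qN^q$. Now use
$$
\sup_I\|T\|^q\le|I|^{-1}\int_I\|T\|^q+q\int_I\|T\|^{q-1}\|\partial_kT\|
$$
and sum over the pairs. This yields $\mathbb EB^q\lesssim_qN^3$ for all $q\ge2$, so $B$ is tame. As $\|T_{n,m}^{-1}\|=\|T_{n,m}\|$, property (1) holds with $B^2$.

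Fix $k$ and $1\le m\le n\le2N$. For $\xi\in\mathbb C$, put $y_j=T_{j,m}\xi/\zeta_j$. Preservation of area gives $\operatorname{Im}y_j=(\rho_j/\rho_m)\operatorname{Im}y_m$. Real-linearity gives
$$
y_{j'}=\operatorname{Re}y_j+(\operatorname{Im}y_j)\,\frac{T_{j',j}(i\zeta_j)}{\zeta_{j'}}.
$$
Hence $|y_{j'}|\le|y_j|+B^2(\rho_j/\rho_m)|y_m|$ when $j\le j'\le\min(2j,2N)$.

Pass from $m$ to $n$ through the powers of two $L$ strictly between them. Each satisfies $L\le N$ and $\rho_L/\rho_m\le2B^2\Theta_N/m$. Also $1\le2\Theta_N/m$. Therefore
$$
\frac{|T_{n,m}\xi|}{|\zeta_n|}\lesssim B^4\log(2N)\,\frac{\Theta_N}{m}\,\frac{|\xi|}{|\zeta_m|}.
$$
Insert this in the identity
$$
\zeta_n(k')-\zeta_n(k)=\sum_{m=1}^nT_{n,m}(k)\big(T_m(k')-T_m(k)\big)\zeta_{m-1}(k').
$$
Take $B_N=CB^4\log^2(2N)$ with $C$ large. Then $\mathcal E=\max_{n\le2N}|\zeta_n(k')/\zeta_n(k)-1|$ satisfies $\mathcal E\le\frac\eta4(1+\mathcal E)$. This gives (2). ∎

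### 4.3. Integrals over the energy

**Proposition 4.3.** *Let $p\ge1$ and $r\ge0$ satisfy $\bar a^2(2p+r-1)\le1$. Then*
$$
\int_I(\rho_N^*)^p\,(\Theta_N/N)^r\,dk\le N^{\bar a^2p(p-1)+o(1)}.
$$

*Proof.* Put $\phi=\bar a^2p(p-1)$. The function $(\rho_N^*)^p\Theta_N^r$ is bounded by a sum of $O(\log^32N)$ terms
$$
\Pi=(\rho_N/\rho_X)^p(M\rho_L/\rho_M)^r .
$$
The points $X,M,L$ cut $[1,N]$ into at most four intervals $[m,n]$. The term $\Pi$ is $M^r$ times a product of factors $(\rho_n/\rho_m)^s$, one for each interval.

Outside $[M,L]$ we have $s\in\{0,p\}$, so $a^2s(s-1)\le\phi$. Inside $[M,L]$ we have $s\in\{r,p+r\}$, so
$$
a^2s(s-1)\le\phi+\bar a^2r(2p+r-1)\le\phi+r.
$$
If $\pi/2\notin I$, successive conditioning and Lemma 4.1 give $\mathbb E\Pi\lesssim M^rN^\phi(L/M)^r\le N^{\phi+r}$. The result then follows from Markov's inequality and Borel–Cantelli.

Now suppose that $\pi/2\in I$, and fix a small $\varepsilon>0$. At $k=\pi/2$, Lemma 4.1 gives
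$$
\mathbb P(\rho_L/\rho_M>K^\varepsilon)\lesssim K^{2a^2s^2-\varepsilon s}\qquad (M\le L\le K,\ s>0).
$$
The exponent is negative for small $s$. So almost surely, for large $K$, all these ratios are at most $K^\varepsilon$, and $\Theta_K(\pi/2)\le K^{1+\varepsilon}$. By Lemma 4.2(2), the events
$$
\Omega_C=\big\{\rho_L(k)/\rho_M(k)\le CK^\varepsilon\text{ whenever }M\le L\le K,\ k\in I,\ |k-\tfrac\pi2|\le K^{-1-2\varepsilon}\big\}
$$
exhaust the probability space, up to a null set, as $C\to\infty$.

Given $k$, let $K\le N$ be maximal with $K^{1+2\varepsilon}\delta\le1$, taking $K=1$ if there is no such $K$. Split the factors of $\Pi$ at time $K$. On $\Omega_C$, those before $K$ contribute at most $(CN^\varepsilon)^{4(p+r)}$. If $K<N$, then $1/(K\delta)\lesssim N^{2\varepsilon}$, and Lemma 4.1 bounds the later factors as before, with a loss $N^{O(\varepsilon)}$.

Thus $\mathbb E[\mathbf 1_{\Omega_C}\Pi]\lesssim_CN^{\phi+r+O(\varepsilon)}$ uniformly in $k$. We conclude as before, letting $C\to\infty$ and $\varepsilon\to0$. ∎

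## 5. Decay estimates

In this section $\bar a<1$, and $g$ is supported in a compact interval $I'$ in the interior of $I$. Fix a smooth cutoff $0\le w\le1$, supported in the interior of $I$ and equal to one on $I'$.

### 5.1. Oscillatory integrals with rough amplitudes

Let $0\le\sigma\le1$. Call a continuous function $A$ supported in $I'$ *$(p,\sigma,Z)$-regular at scale $N$* if
$$
\|A\|_p\le Z,\qquad \|A(\cdot+h)-A\|_p\le Z(N|h|)^\sigma\quad(h\in\mathbb R).
$$

**Lemma 5.1.** *Let $A$ be such a function, and let $\varphi(k)=-2t\cos k-yk$ with $t,y\in\mathbb R$.*

1. *Suppose that $1<p\le2$, $R\ge N$, $|t|\lesssim R$, and $|\varphi'|\gtrsim R$ on $I$. Then $[e^{i\varphi}A]_N\lesssim N^{-1/p'}(N/R)^\sigma Z$. For $R=N$ this holds for all $t,y$.*
2. *Suppose that $\pi/2\notin I$, $t\ge1$, $2\le p<\infty$ and $\sigma=\frac12-\frac1p$. Then $[e^{i\varphi}A]_N\lesssim N^{-1/2}(N/t)^\sigma Z\log(2t)$.*

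*Proof.* Let $\theta$ be a smooth function supported in $I$, with $|\theta|\le1$. Assume that $|\varphi'|\gtrsim L$ and $|\theta'|+|\varphi''|/L\lesssim\Gamma$ on its support. Let $\kappa$ satisfy $[f]_N\le\kappa\|f\|_p$ for all $f$ supported there. We claim that
$$
[e^{i\varphi}\theta A]_N\lesssim\kappa Z\big((N/L)^\sigma+(\Gamma/L)^\sigma\big). \tag{5.1}
$$
If $L\le\max(N,\Gamma)$, this is trivial and needs no hypothesis on $\varphi$. Otherwise put $A_1=A*L\mathbf 1_{[0,1/L]}$. Then $\|A_1\|_p\le Z$ and
$$
\|A-A_1\|_p+L^{-1}\|A_1'\|_p\lesssim Z(N/L)^\sigma.
$$
With $f=\theta A_1/(i\varphi')$, we have $e^{i\varphi}\theta A_1=(e^{i\varphi}f)'-e^{i\varphi}f'$. Integration by parts gives $[(e^{i\varphi}f)']_N\le4N[e^{i\varphi}f]_N$. Since $\|f\|_p\lesssim Z/L$ and $\|f'\|_p\lesssim Z(N/L)^\sigma+Z\Gamma/L$, we obtain (5.1).

Part (1) follows from (3.1) and (5.1), with $\theta=w$, $L=R$ and $\Gamma=1$.

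For (2), split $w$ by a smooth dyadic partition of unity in the variable $\varphi'$. The piece $L=1$ has $|\varphi'|\lesssim1$, and the other pieces have $|\varphi'|\asymp L$. Only $O(\log2t)$ pieces are nonzero. As $|\varphi''|\asymp t$, the piece $L$ is supported on a set of measure $\lesssim\ell:=L/t$, and we may take $\Gamma=1+t/L$. By (3.1) with exponents $1$ and $2$, and Hölder's inequality,
$$
\kappa\lesssim N^{-1/2}\ell^\sigma\min(1,N\ell)^{1/2}\le N^{-1/2}\ell^\sigma\min(1,N\ell)^\sigma .
$$
So (5.1) bounds each piece by a constant times
$$
N^{-1/2}Z\big((\ell N/L)^\sigma+(N\ell^2t/L^2)^\sigma\big)=2N^{-1/2}(N/t)^\sigma Z.\qquad∎
$$

**Lemma 5.2.** *Let $p\ge1$ and $0\le\sigma\le1$, and let $g_0\in C^1$ be supported in $I'$. There is a tame family $\widetilde B_N$ with the following property. For $x\le2N$, $N<n\le2N$ and $\|G\|_{C^1}\le1$, the functions*
$$
g_0\,u(x)\rho_{n-1}G(k,z_n)\qquad\text{and}\qquad g_0\,Y_{n-1}G(k,z_n)
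$$
*are $(p,\sigma,Z)$-regular at scale $N$ with $Z=\widetilde B_N\|\mathfrak m\,(\Theta_N/N)^\sigma\|_{L^p(I)}$. Here $\mathfrak m=\rho_N^*$ for the first function and $\mathfrak m=N^{\bar a^2/2}(\rho_N^*)^{1/2}$ for the second.*

*Proof.* Let $A$ be either function. The tame factor $\widetilde B_N$ may grow from line to line. Choose $X\le N$ with $X\le x\le2X$. We have $u(x)=\operatorname{Im}\zeta_x/\sin k$ and $\rho_X^{-1/2}\rho_N\lesssim\rho_N^*$. So Lemma 4.2(1) and (2.4) give $|A|\le\widetilde B_N\mathfrak m$.

Let $k,k'\in I$, and suppose that $\eta=B_N\Theta_N(k)|k-k'|\le1$. By Lemma 4.2(2), each $\zeta_j$ with $j\le 2N$ has relative change $O(\eta)$ between $k$ and $k'$. So does $c_{n-1}e^{i(n-1)k}$, because $\Theta_N\ge N$. Hence $|A(k)-A(k')|\le\widetilde B_N\mathfrak m(k)\eta^\sigma$.

The same argument applies with $k,k'$ exchanged. If both values of $\eta$ exceed one, we use $|A(k)|+|A(k')|$ instead. In all cases,
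$$
|A(k)-A(k')|\le\widetilde B_N|k-k'|^\sigma\big((\mathbf 1_I\mathfrak m\Theta_N^\sigma)(k)+(\mathbf 1_I\mathfrak m\Theta_N^\sigma)(k')\big).
$$
This extends to all real $k,k'$, since $I'$ has positive distance from the complement of $I$. Taking $L^p$ norms finishes the proof. ∎

### 5.2. Reduction to integer times

Let $\nu$ be a finite complex measure on $I'$, and let $h\in C^3(I)$. Expanding $e^{-itE}wh$ in a Fourier series in $E\in[-\pi,\pi]$ gives
$$
\Big|\int e^{-itE}h\,d\nu\Big|\lesssim\|h\|_{C^3}\sum_{j\in\mathbb Z}(1+|t-j|)^{-3}\Big|\int e^{-ijE}d\nu\Big|. \tag{5.2}
$$
Write $\langle x,t\rangle=\max(x,|t|)$. By (5.2), a bound by $\langle x,t\rangle^{-\beta}$ with $|\beta|\le1$ extends from integer to real times.

Put $\tilde g=g/(2\sin k)$, and define the transmitted and reflected waves by
$$
F_x(t)=\int e^{-itE}\frac{\tilde g}{\zeta_x}\,dk,\qquad \mathcal R_x(t)=\psi_t(x)-\int e^{-itE}g\,u(x)\rho_x\,dk .
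$$
Since $u(x)=\operatorname{Im}\zeta_x/\sin k$,
$$
\psi_t(x)=\mathcal R_x(t)+iF_x(t)-i\overline{F_x(-t)}. \tag{5.3}
$$

### 5.3. The reflected wave

**Proposition 5.3.** *For all $x\in\mathbb N$ and $t\in\mathbb R$, we have $|\mathcal R_x(t)|^2\le\langle x,t\rangle^{-D(\bar a)+o(1)}$.*

*Proof.* Take
$$
p=\min(2,1/\bar a),\qquad \sigma=\frac1{p'}-\bar a^2(p-1)=\frac{D(\bar a)}2 .
$$
The quantity $\bar a^2(2p+p\sigma-1)$ equals $\bar a^2(4-2\bar a^2)$ if $\bar a\le1/2$, and $1-(1-\bar a)^3$ otherwise. In both cases it is at most one. Proposition 4.3 with $r=p\sigma$ therefore gives
$$
N^{-1/p'}Z_N\le N^{-\sigma+o(1)},\qquad\text{where } Z_N=\|\rho_N^*(\Theta_N/N)^\sigma\|_p .
$$
By (2.1),
$$
\mathcal R_x(t)=\sum_{N>x/2}\int e^{-itE}g\,u(x)\,(\rho_{2N}-\rho_{\max(N,x)})\,dk. \tag{5.4}
$$
For $N\le R$, let $\mathcal T$ consist of the integer pairs $\tau=(x,t)$ with $1\le x<2N$ and $R\le\langle N,t\rangle<2R$. Set
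$$
f_\tau=e^{-itE}g\,u(x),\qquad n_\tau=\max(N,x),\qquad n'_\tau=2N.
$$
By Lemmas 5.1(1) and 5.2, Corollary 3.2 applies to $W=\rho$ with $\Sigma_{N,R}=N^{-1/p'}(N/R)^\sigma Z_N$. So for integer $t$, the term of index $N$ in (5.4) is at most $\langle N,t\rangle^{-\sigma+o(1)}$. Sum over $N$ and apply (5.2). ∎

### 5.4. The transmitted wave

**Proposition 5.4.** *Suppose that $\pi/2\notin I$. Then*
$$
|F_x(t)|^2\le\langle x,t\rangle^{-D_\infty(\bar a)+\bar a^2-\underline a^2+o(1)}\quad\text{for all }x,t,
$$
*and*
$$
|F_x(t)|^2\le\langle x,t\rangle^{-D(\bar a)+o(1)}\quad\text{for }t\le x/8 .
$$

*Proof.* Let $\varphi=-2t\cos k-xk$, so that $F_x(t)=\int e^{i\varphi}\tilde g\,Y_x/c_x\,dk$. We first omit $1/c_x$ and estimate, at integer times,
$$
\widetilde F_x(t)=\int e^{i\varphi}\tilde gY_x\,dk=\int e^{i\varphi}\tilde gY_1\,dk+\sum_{N<x}\int e^{i\varphi}\tilde g\,(Y_{\min(2N,x)}-Y_N)\,dk .
$$
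Call $(x,t)$ *ballistic* if $x/4\le t\le x/\min_I\sin k$. We apply Corollary 3.2 to the pairs with $x>N$ and $R\le\langle x,t\rangle<2R$, treating the two kinds of pairs separately.

*Non-ballistic pairs.* Here $|\varphi'|\gtrsim R$ on $I$, so the term with $Y_1$ is $O(R^{-1})$. Use Lemmas 5.1(1) and 5.2 with $p=2$ and $\sigma=D(\bar a)/2$. Since $D(\bar a)\le1-\bar a^2$, Proposition 4.3 applies with exponents $(1,D(\bar a))$. The block $N$ contributes at most
$$
R^{o(1)}N^{-1/2}(N/R)^\sigma N^{\bar a^2/2}\le R^{-\sigma+o(1)} .
$$
Thus $|\widetilde F_x(t)|^2\le R^{-D(\bar a)+o(1)}$.

*Ballistic pairs.* Here $x\asymp t\asymp R$, and the term with $Y_1$ is $O(R^{-1/2})$ by van der Corput's lemma. Set
$$
s=\frac1{\bar a}\ \text{ if }\bar a\le\tfrac12,\qquad s=\frac{1+2\bar a^2}{3\bar a^2}\ \text{ if }\bar a>\tfrac12 .
$$
In both cases $1\le s\le1/\bar a$ and $\bar a^2(3s-2)\le1$. Use Lemmas 5.1(2) and 5.2 with $p=2s$ and $\sigma=\frac12-\frac1{2s}$, and Proposition 4.3 with exponents $(s,s-1)$. The block $N$ contributes at most
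$$
R^{o(1)}N^{-1/2}(N/R)^\sigma N^{\bar a^2s/2}\le R^{-\sigma+o(1)}.
$$
Hence $x^{-\underline a^2}|\widetilde F_x(t)|^2\le R^{-(1-1/s+\underline a^2)+o(1)}$.

The number $1-1/s+\bar a^2$ equals $1-\bar a+\bar a^2$ if $\bar a\le1/2$. Otherwise it equals $(1+2\bar a^4)/(1+2\bar a^2)\ge1/2$. In either case it is at least $D_\infty(\bar a)$.

Finally, restore $1/c_x$ by means of (5.2) and (2.5). This proves the first bound. If $t\le x/8$, every ballistic pair $(x,j)$ has $|t-j|\gtrsim\langle x,t\rangle$. These pairs contribute at most $\langle x,t\rangle^{-2+o(1)}$ to (5.2), which proves the second bound. ∎

## 6. Thick energies

In this section $\pi/2\notin I$ and $\bar a<1$. We first show that a centred product, restarted at a late time, nearly preserves integrals.

**Lemma 6.1.** *Take either $W=W^{(s)}$ with $s\ge1$, $1<p\le2$ and $\bar a^2s^2p<1$, or $W=Y$ with $p=2$. Let $f\in C(I)$ be $\mathcal F_M$-measurable, with $0<\|f\|_p\le1$. Then for every $\varepsilon>0$,*
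$$
\mathbb E\sup_{N\ge M}\Big|\int_If\Big(\frac{W_N}{W_M}-1\Big)dk\Big|^{1/3}\lesssim_\varepsilon M^{(-1/p'+\varepsilon)/3}.
$$

*Proof.* For $N\ge M$, put $\Delta_N=\int_If(W_{2N}-W_N)/W_M\,dk$ and $Z_N=\|fW_N/W_M\|_p$. Apply Proposition 3.1 to the single function $f/(W_MZ_N)$. By (3.1) and Lemma 4.2(1),
$$
\|\Delta_N/Z_N\|_{L^2(\mathbb P)}\lesssim N^{-1/p'+\varepsilon}.
$$
By (2.4), $|W_N/W_M|$ is at most $e^{C\Xi}$ times
$$
(\rho_N/\rho_M)^s(N/M)^{-a^2s(s-1)}\qquad\text{or}\qquad(\rho_N/\rho_M)^{1/2}(N/M)^{a^2/2}
$$
in the two cases. Lemma 4.1 therefore gives $\mathbb E[e^{-C\Xi}Z_N]\lesssim(N/M)^\vartheta$, with $\vartheta=\bar a^2s^2(p-1)$ or $\vartheta=\bar a^2/2$. In both cases $\vartheta<1/p'$.

Hölder's inequality for three factors yields
$$
\mathbb E|\Delta_N|^{1/3}\lesssim\big(N^{-1/p'+\varepsilon}(N/M)^\vartheta\big)^{1/3}.
$$
We may assume that $\varepsilon<1/p'-\vartheta$. Summing over $N\ge M$ gives the result. ∎

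**Proposition 6.2.** *Let $1<s<1/a_\chi$ and $0<\varepsilon<1$, and put $\alpha=a_\chi^2(2s-1)$. There is a compact interval $I\not\ni\pi/2$, on which $g$ does not vanish, with the following property. Almost surely, for all large $N$, the set*
$$
\mathcal G_N=\{k\in I:\ \rho_N(k)\ge N^{\alpha-\varepsilon},\ \Theta_N(k)\le N^{1+\varepsilon}\}
$$
*has Lebesgue measure at least $N^{-a_\chi^2s^2-(s+1)\varepsilon}$.*

*Proof.* Let $\phi(s)=a_\chi^2s(s-1)$. Choose $0<h\le\varepsilon/2$ with $1\le s-h$ and $s+h<1/a_\chi$. Then choose $I\subset\{g\ne0\}\setminus\{\pi/2\}$ with $\underline a^2s(s-1)\ge\phi(s)-h\varepsilon/4$. Note that $\bar a\le a_\chi$.

Apply Lemma 6.1 with $f$ constant and $p$ close to one. With probability tending to one as $M\to\infty$, we have $\int_IW^{(s)}_N/W^{(s)}_M\,dk\ge|I|/2$ for all $N\ge M$. Since $\min_IW^{(s)}_M>0$, it follows that $\liminf_N\int_IW_N^{(s)}dk>0$ almost surely. By (2.4), there is a random $c>0$ with
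$$
\int_I\rho_N^s\,dk\ge cN^{\phi(s)-h\varepsilon/4}. \tag{6.1}
$$

Since $a_\chi^2(2(s+h)-1)\le a_\chi^2(s+h)^2<1$, Proposition 4.3 applies with exponents $(s+h,0)$, $(s-h,0)$ and $(s,h)$. Also $\phi(s\pm h)\le\phi(s)\pm h\alpha+h^2$. By Markov's inequality in $k$, each of the sets
$$
\{\rho_N>N^{\alpha+\varepsilon}\},\qquad\{\rho_N<N^{\alpha-\varepsilon}\},\qquad\{\Theta_N>N^{1+\varepsilon}\}
$$
contributes at most $N^{\phi(s)-h\varepsilon/2+o(1)}$ to (6.1).

So for large $N$, half of the integral comes from the part of $\mathcal G_N$ where $\rho_N\le N^{\alpha+\varepsilon}$. The claim follows because $\phi(s)-s\alpha=-a_\chi^2s^2$. ∎

## 7. Proofs of Theorems 1.1, 1.2 and Corollary 1.3

Below, $s$ and $\varepsilon$ run through countable sets, so the exceptional null sets can be combined. Note that $\psi_{-t}=\overline{\psi_t}$.

### 7.1. Proof of Theorem 1.1

The function $g\rho_1$ is smooth, so $\psi_t(1)-\mathcal R_1(t)$ decays rapidly. We may choose $I$ in §5 with $\bar a$ arbitrarily close to $a_\chi$. Proposition 5.3 then gives $|\psi_t(1)|^2\le t^{-D(a_\chi)+o(1)}$.

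Conversely, fix a realization for which $|\psi_t(1)|=O((1+|t|)^{-\beta})$ with $0<\beta<1/2$. We show that $2\beta\le D(a_\chi)$. The Fourier transform of the positive measure $\nu=\chi^2\mu$ obeys the same bound. Take $I$ and $\mathcal G_N$ from Proposition 6.2, and put $\mathcal K_N=\sum_{n\le N}u(n)^2$. By Lemma 4.2(1), for large $N$,
$$
\mathcal K_N\lesssim B_N\sum_{M\le N}\frac M{\rho_M}\lesssim B_N\log(2N)\frac{\Theta_N}{\rho_N}\le N^{1-\alpha+3\varepsilon}\qquad\text{on }\mathcal G_N. \tag{7.1}
$$

By orthonormality, $|P(E)|^2\le\mathcal K_N(E)\int|P|^2d\mu$ for every polynomial $P$ of degree less than $N$. Fix a constant $b\ge\max(2,\|H\|)$, write $E=b\cos\vartheta$, and take
$$
P(b\cos\vartheta')=\frac1N\sum_{n=0}^{N-1}\cos n\vartheta\,\cos n\vartheta'.
$$
For $E\in2\cos I$, we have $P(E)=\frac12+O(1/N)$, and $|P(E')|\lesssim(1+N|E-E'|)^{-1}$ on $[-b,b]$. Since $\chi^2$ is bounded below near $2\cos I$, for large $N$,
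$$
\frac1{\mathcal K_N(E)}\lesssim\int\frac{d\nu(E')}{1+N^2(E-E')^2}+N^{-2}.
$$
The kernel has Fourier transform $\pi N^{-1}e^{-|t|/N}$. Plancherel's theorem gives $\int_I\mathcal K_N^{-2}dk=O(N^{-1-2\beta})$. Comparing this with (7.1) and Proposition 6.2, we obtain
$$
2\beta\le1+a_\chi^2s^2-2\alpha+(s+7)\varepsilon=1+a_\chi^2(s^2-4s+2)+(s+7)\varepsilon.
$$
As $\varepsilon\to0$ and $s\uparrow\min(2,1/a_\chi)$, the right side tends to $D(a_\chi)$. ∎

### 7.2. Proof of Theorem 1.2

*Step 1: the dispersive estimate.* Fix a small $\eta>0$. Split $\chi$ into finitely many smooth pieces, each associated with an interval $I\not\ni\pi/2$ on which $\bar a\le a_\chi+\eta$ and $\bar a^2-\underline a^2\le\eta$. Apply (5.3) and Propositions 5.3 and 5.4 to each piece, and let $\eta\to0$. This gives $\|\psi_t\|_{\ell^\infty}^2\le t^{-D_\infty(a_\chi)+o(1)}$.

If $a_\chi\ge1/3$, the exponent is sharp by Theorem 1.1. From now on let $a_\chi<1/3$. It suffices to show that, almost surely, any bound $\|\psi_t\|_{\ell^\infty}=O((1+|t|)^{-\beta})$ with $0<2\beta<D(a_\chi)$ forces $2\beta\le1-a_\chi+a_\chi^2$. Take $I$ and $\mathcal G_N$ from Proposition 6.2, with $\varepsilon$ small.

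*Step 2: a dual inequality.* Assume such a bound. By Propositions 5.3 and 5.4, $\mathcal R_x(t)=O(x^{-\beta})$ for all $t$, and $F_x(t)=O(x^{-\beta})$ for $t\le x/8$. By (5.3), $F_x(t)=O(x^{-\beta})$ for all real $t$.

Let $h\in C^1$ be supported in a subinterval of $I$ of length $\ell\le x^{-1/2}$. Regard $f=e^{ixk}h/\tilde g$ as a function of $E$. Subtracting a tangent line from the phase $xk(E)$ does not change $\|\hat f\|_{L^1}$. The remaining phase has derivative $O(x\ell)=O(1/\ell)$.

We use the inequalities $\|\hat f\|_{L^1}\lesssim\|f\|_2^{1/2}\|f'\|_2^{1/2}$ and $\|h\|_2\le\ell\|h'\|_2$. They give $\|\hat f\|_{L^1}\lesssim\ell^{1/2}\|h'\|_2$. By Fourier inversion,
$$
\Big|\int h\,\frac{Y_x}{c_x}\,dk\Big|\le C\,x^{-\beta}\ell^{1/2}\|h'\|_2, \tag{7.2}
$$
where $C$ is random but independent of $x,\ell,h$.

*Step 3: the test function.* The following construction does not use the assumption of Step 2. Put $x=N^2$ and $\ell=N^{-1-2\varepsilon}$, and take a dyadic $M\asymp N^{1+3\varepsilon}$. Let $k_0=\min\mathcal G_N$, or $k_0=\min I$ if $\mathcal G_N$ is empty.

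Choose an interval $I_0\subset I$ of length $\ell$ containing $k_0$. Choose a smooth $\theta$ supported in $I_0$, with $0\le\theta\le1$, $\int\theta=\ell/2$ and $|\theta'|\lesssim1/\ell$. Both can be taken $\mathcal F_N$-measurable. Set
$$
h=\theta\,\frac{c_x}{Y_M}=\theta\,\frac{c_x}{c_M}\,e^{-iMk}\,T_{M,N}\zeta_N .
$$
Apply Lemma 6.1 to $Y$ and $\ell^{-1/2}\theta$, with $\varepsilon/8$ in place of $\varepsilon$. As $M\ell\asymp N^\varepsilon$, with probability tending to one we have
$$
\Big|\int h\,\frac{Y_x}{c_x}\,dk\Big|=\Big|\int\theta\,\frac{Y_x}{Y_M}\,dk\Big|\ge\frac\ell4. \tag{7.3}
$$

Next we estimate the factors of $h$ on $I_0$.

- Almost surely, for large $N$, we have $B_N\Theta_N(k_0)\ell\le1$. Lemma 4.2(2) then gives $|\zeta_N|\lesssim N^{-(\alpha-\varepsilon)/2}$ and $\Theta_N\lesssim N^{1+\varepsilon}$ on $I_0$. A second application gives $|\zeta_N'|\le B_N\Theta_N|\zeta_N|\le M|\zeta_N|$ there.
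- By (2.4), $|c_x/c_M|\le e^{O(\Xi)}N^{a_\chi^2/2}$, and the logarithmic derivative of $c_x/c_M$ is $O(N)$.
- Lemma 4.1 and the product rule give $\mathbb E\big(\|T_{M,N}\|^2+M^{-2}\|\partial_kT_{M,N}\|^2\big)\lesssim(M/N)^2$ at each $k\in I$. These matrices are independent of $I_0$.

Apply Markov's inequality to the integral over $I_0$ of the last expression. With probability tending to one,
$$
\ell^{1/2}\|h'\|_2\le N^{(a_\chi^2-\alpha)/2+10\varepsilon}. \tag{7.4}
$$

*Step 4: conclusion.* Almost surely, (7.3) and (7.4) hold together for infinitely many $N$. Inserting them in (7.2) gives
$$
2\beta\le1+\tfrac12(a_\chi^2-\alpha)+12\varepsilon=1+a_\chi^2-a_\chi^2s+12\varepsilon .
$$
Let $\varepsilon\to0$ and $s\uparrow1/a_\chi$. ∎

### 7.3. Proof of Corollary 1.3

The restricted measure is a limit in total variation of measures $\chi_j\mu$ with $a_{\chi_j}<1$. By Theorem 1.1, its Fourier transform is almost surely a uniform limit of functions vanishing at infinity. By Wiener's theorem, such a measure has no atoms. ∎

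## Appendix. Proof of Lemma 4.1

We use the standard perturbed test function argument (see, e.g., [FGPS]). Start the recursion (2.2) from $\zeta_m=\xi$, and put
$$
h_1(z)=2s\operatorname{Re}\frac z{1-e^{-2ik}},\qquad h_2(z)=-s(s+1)\operatorname{Re}\frac{z^2}{1-e^{-4ik}}.
$$

Suppose first that $m\ge1/\delta$. The function $h=h_1+h_2$ satisfies $\|h\|_{C^2(\mathbb T)}\lesssim1/\delta$ and
$$
h(z)-h(e^{-2ik}z)=2s\operatorname{Re}z-s(s+1)\operatorname{Re}z^2 .
$$
For $j\ge m$, put $Q_j=\rho_j^s\exp(a^2h(z_{j+1})/j)$, so that $Q_j\asymp\rho_j^s$. By (2.2), for $j>m$,
$$
\frac{h(z_{j+1})}j-\frac{h(z_j)}{j-1}=\frac{h(e^{-2ik}z_j)-h(z_j)}j+\frac{v_jb_j}j+O\Big(\frac1{\delta j^2}\Big),
$$
where $b_j=O(1/\delta)$ is $\mathcal F_{j-1}$-measurable.

Combine this with (2.3). The terms linear in $v_j$ have conditional mean zero. The oscillating terms of order $1/j$ cancel in conditional mean, because $\mathbb Ev_j^2=a^2/j$. Hence
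$$
\mathbb E[Q_j\mid\mathcal F_{j-1}]=Q_{j-1}\Big(1+\frac{a^2s(s-1)}j+O\big(j^{-3/2}+\delta^{-1}j^{-2}\big)\Big).
$$
The errors have bounded sum over $j>m$. So $\mathbb E\rho_n^s\lesssim(n/m)^{a^2s(s-1)}$.

For arbitrary $m$, repeat the argument with $h=h_1$, which is bounded in $C^2(\mathbb T)$, and bound the remaining term $s(s+1)\operatorname{Re}z^2$ by $|s(s+1)|$. This gives
$$
\mathbb E\rho_n^s\lesssim(n/m)^{a^2s(s-1)+a^2|s(s+1)|}.
$$
Use this second bound up to time $\min(n,\max(m,\lceil1/\delta\rceil))$, and the first bound conditionally afterwards. ∎
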